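\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage{fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{A covariance criterion for multiple valleys of Gaussian fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{60G15, 60G70, 82B44}
\keywords{Gaussian fields, multiple valleys, disorder chaos, spin glasses}

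\begin{abstract}
We show that a homogeneous Gaussian field has exponentially many nearly orthogonal near-maximizers if and only if its covariance matrix satisfies an explicit eigenvalue condition. For such fields this answers a question of Chatterjee, Dembo and Ding. For fields without symmetry, a form of the same condition is equivalent to the hereditary multiple valley property, to exponentially strong chaos of the maximizer, and to a super-Gaussian upper tail of the maximum. As an application we determine which Gaussian Ising spin glasses of bounded local variance have multiple valleys.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the geometry of the highest points of a mean zero Gaussian field. Throughout, $\{\eta_{n,v}:v\in V_n\}$ is a sequence of such fields, whose covariance matrices $R_n$ satisfy, for fixed $\alpha>0$ and $\lambda>1$,
\begin{equation}\label{eq:norm}
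\alpha n\le R_n(v,v)\le n\quad\text{for all } v\in V_n,\qquad |V_n|\le\lambda^n .
\end{equation}
We write $g_n(S)=\E[\max_{v\in S}\eta_{n,v}]$, with $g_n(\emptyset)=-\infty$. For $S_n=V_n$ the following notion is that of \cite[Definition 1.4]{CDD}.

\begin{definition}\label{def:mv}
The sets $S_n\subseteq V_n$ carry multiple valleys if for all $\delta,\eps>0$ there is $c>0$ such that, with probability tending to one, some $W_n\subseteq S_n$ satisfies
\begin{enumerate}[(a)]
\item $|W_n|\ge e^{cn}$;
\item $R_n(u,v)\le\eps n$ for all distinct $u,v\in W_n$;
\item $\eta_{n,v}\ge g_n(V_n)-\delta n$ for all $v\in W_n$.
\end{enumerate}
The fields exhibit multiple valleys if this holds for $S_n=V_n$. They do so hereditarily if it holds whenever $g_n(S_n)=g_n(V_n)-o(n)$.
\end{definition}

Chatterjee, Dembo and Ding \cite{CDD} proved that extremal fields exhibit multiple valleys, and asked for an explicit condition on the covariance that is equivalent to this property. Our first theorem gives one for \emph{homogeneous} fields, meaning that the permutations of $V_n$ which preserve $R_n$ act transitively. Stationary fields on finite groups are homogeneous, and so are Ising spin glasses with independent centered Gaussian couplings.

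\begin{theorem}\label{thm:hom}
A sequence of homogeneous fields satisfying \eqref{eq:norm} exhibits multiple valleys if and only if the following holds. For all $K,\eps>0$ there is $c>0$ such that, for all large $n$ and every $S\subseteq V_n$ with $|S|\ge e^{-cn}|V_n|$,
\begin{equation}\label{eq:eig}
\text{the $\lfloor Kn\rfloor$ largest eigenvalues of }(R_n(u,v))_{u,v\in S}\text{ sum to at most }\eps n|S| .
\end{equation}
\end{theorem}

The trace of this matrix is of order $n|S|$. Thus multiple valleys fail only when $O(n)$ principal components explain a fixed share of the variance on a set of density $e^{-o(n)}$.

\begin{remark}
The linear field $\sum_{i\le n}\sigma_iZ_i$ on $\{-1,1\}^n$, with $Z_i$ i.i.d.\ standard Gaussian, has covariance of rank $n$ and violates \eqref{eq:eig}. The disjoint union of $k_n$ independent copies of it, where $k_n\to\infty$ slowly, satisfies \eqref{eq:eig} for $S=V_n$ but not when $S$ is a single copy. So the subsets $S$ cannot be dispensed with.
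\end{remark}

Without homogeneity, a field can owe its valleys to one part of $V_n$ while another part, with the same expected maximum, has none. The hereditary property rules this out, and we characterize it for all fields. Let $v_n^*$ be the maximizer of $\eta_n$, sites that carry the same random variable being merged. Let $v_n^*(t)$ be the maximizer of $t\eta_n+\sqrt{1-t^2}\,\eta_n'$, where $\eta_n'$ is an independent copy of $\eta_n$. Denote by $\mathcal Q_n(K)$ the set of matrices $Q$ of rank at most $Kn$ such that $Q$ and $R_n-Q$ are positive semidefinite.

\begin{theorem}\label{thm:main}
For any sequence of fields satisfying \eqref{eq:norm}, the following are equivalent.
\begin{enumerate}[\rm(i)]
\item The fields exhibit multiple valleys hereditarily.
\item For all $K,\eps>0$ there is $c>0$ such that, for all large $n$ and all $Q\in\mathcal Q_n(K)$,
\[
g_n(\{v:Q(v,v)\ge\eps n\})\le g_n(V_n)-cn .
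\]
\item For all $K,\eps>0$ there is $c>0$ such that, for all large $n$ and all $Q\in\mathcal Q_n(K)$,
\[
\P\big(Q(v_n^*,v_n^*)\ge\eps n\big)\le e^{-cn}.
\]
\item For all $t\in(0,1)$ and $\eps>0$ there is $c>0$ such that, for all large $n$,
\[
\P\big(|R_n(v_n^*,v_n^*(t))|\ge\eps n\big)\le e^{-cn}.
\]
\item $\displaystyle\lim_{z\downarrow0}\ \liminf_{n\to\infty}\ -\frac1{z^2n}\log\P\Big(\max_{v\in V_n}\eta_{n,v}\ge g_n(V_n)+zn\Big)=\infty$.
\end{enumerate}
For homogeneous fields, each of these is equivalent to the condition of Theorem~\ref{thm:hom}.
\end{theorem}

\begin{remark}
The links between superconcentration, chaos and multiple valleys were discovered by Chatterjee \cite{Cha08,Cha09}. The general bound of Ding, Eldan and Zhai \cite{DEZ} on the number of valleys is in terms of the variance of the maximum, and gives polynomially many for the SK model. Those authors also asked for explicit conditions under which Gaussian concentration can be improved. The equivalence of (ii) and (v) is an answer near the origin of the upper large deviation scale.

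Bounds of exponential strength were obtained for particular classes of fields. Extremal fields, the class treated in \cite{CDD}, satisfy (v) by a union bound. Chen, Handschy and Lerman \cite{CHL} proved (iv) and multiple valleys for mixed even $p$-spin models, following work of Chen and Sen \cite{CS} on spherical models. Eldan \cite{Eld} proved ground state chaos for all mixed $p$-spin models, without an exponential rate. Chen, Guionnet, Ko, Lacroix-A-Chez-Toine and Mourrat \cite{CGKLM} showed that a mixed $p$-spin model satisfies (v) exactly when it has no external field. These four works rely on Parisi-type formulas, and we use none.
\end{remark}

For homogeneous fields $v_n^*$ is uniform, and (iii) can often be checked from the covariance of two random sites.

\begin{coro}\label{cor:two}
Let $u,v$ be independent uniform sites of homogeneous fields satisfying \eqref{eq:norm}. If $\limsup_n n^{-1}\log\E e^{\beta R_n(u,v)}=o(\beta^2)$ as $\beta\downarrow0$, then the fields exhibit multiple valleys and satisfy {\rm(i)--(v)}.
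\end{coro}

\begin{proof}
Fix $K,\eps$ and a large $M$. For small $\kappa>0$ put $m=\lceil\kappa n\rceil$ and $\beta=M\sqrt\kappa$. All moments of $R_n(u,v)$ are nonnegative by the Schur product theorem. Hence, if $\kappa$ is small and $n$ is large,
\[
\E R_n(u,v)^{2m}\le(2m/\beta)^{2m}\,\E e^{\beta R_n(u,v)}\le(5e\kappa n^2/M^2)^m .
\]
Let $Q\in\mathcal Q_n(K)$, and let $p$ be the fraction of sites with $Q(v,v)\ge\eps n$. The $m$-th entrywise power of $Q$ has rank at most $\binom{\lfloor Kn\rfloor+m-1}{m}\le(e(K+1)/\kappa)^m$. Comparing its trace with its Frobenius norm, as in Welch's bound \cite{Wel}, and using Schur's theorem again,
\[
\E R_n(u,v)^{2m}\ge\E Q(u,v)^{2m}\ge p^2(\eps n)^{2m}\big(\kappa/(e(K+1))\big)^m .
\]
If $M^2\eps^2\ge5e^3(K+1)$ this gives $p^2\le e^{-m}$, which is (iii).
\end{proof}

Consider now a general Ising spin glass
\begin{equation}\label{eq:ising}
\eta_{n,\sigma}=\sum_{\emptyset\ne A\subseteq\{1,\dots,n\}}J_{n,A}\,Z_A\,\sigma_A,\qquad\sigma\in\{-1,1\}^n,\quad\sigma_A=\prod_{i\in A}\sigma_i,
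\end{equation}
where the $J_{n,A}$ are deterministic and the $Z_A$ are i.i.d.\ standard Gaussian.

\begin{coro}\label{cor:ising}
Suppose that $\alpha n\le\sum_AJ_{n,A}^2\le n$, and that $\sum_{A\ni i}J_{n,A}^2\le C$ for all $i$ and $n$. Then \eqref{eq:ising} exhibits multiple valleys, and satisfies each of {\rm(i)--(v)}, if and only if
\[
\sum_AJ_{n,A}^4=o(n).
\]
\end{coro}

\begin{proof}
For independent uniform sites, $R_n(u,v)$ has the law of $f=\sum_AJ_{n,A}^2\sigma_A$ with $\sigma$ uniform. Write $f=\sum_i\sigma_i\phi_i$, where $\phi_i=\sum_{\max A=i}J_{n,A}^2\sigma_{A\setminus\{i\}}$, and put $\Phi=\sum_i\phi_i^2$. Then $|\phi_i|\le C$, $\E\Phi=\sum_AJ_{n,A}^4$, and flipping one spin changes $\Phi$ by at most $4C^2$. Summing out $\sigma_n,\dots,\sigma_1$ in turn gives $\E e^{2\beta f-2\beta^2\Phi}\le1$. By Cauchy--Schwarz and the bounded differences inequality,
\[
\log\E e^{\beta f}\le\tfrac12\log\E e^{2\beta^2\Phi}\le\beta^2\sum_AJ_{n,A}^4+4C^4\beta^4n .
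\]
So Corollary~\ref{cor:two} gives sufficiency. Conversely, suppose that $\sum_AJ_{n,A}^4\ge\delta n$ for infinitely many $n$. Let $Q$ be the covariance of the part of \eqref{eq:ising} in which $J_{n,A}^2\ge\delta/2$. Its rank is at most $2n/\delta$ and its diagonal entries are at least $\delta n/(2C)$, so (iii) fails.
\end{proof}

\begin{remark}
Corollary~\ref{cor:ising} gives exponentially many valleys and exponential chaos for mixed $p$-spin models with any mixture of orders $p\ge2$ and bounded local variance. The same goes for multi-species models, convex or not, such as the bipartite SK model. It also shows that the spin glass on an arbitrary sequence of $D_n$-regular graphs, with couplings of variance $1/D_n$, has multiple valleys exactly when $D_n\to\infty$. Orthogonality is always measured by the covariance, which on a graph is the bond overlap. For bounded degrees the absence of bond chaos goes back to \cite{Cha09}, whereas the site overlap can be chaotic \cite{Cha23}.
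\end{remark}

The main step is to derive (iv) from (iii). If (iv) fails, there are near-maximizers that are stable under noise. They may form $e^{o(n)}$ competing families, so the maximizer itself can still be chaotic. We reveal the disorder along a Brownian motion and select one family at an early time by a small shift. The delicate point is that the stability of the selected maximizer stays bounded below as the selection time tends to zero. Convexity then forces this stability to appear in the first two Hermite coefficients, and these provide a subspace of dimension $O(n)$.

Three questions remain open.

\medskip\noindent
$\bullet$ Characterize the non-hereditary multiple valley property for fields that are not homogeneous.

\medskip\noindent
$\bullet$ Bound the exponent $c$ of Definition~\ref{def:mv} in terms of the one in \eqref{eq:eig}. Our argument gives no such bound.

\medskip\noindent
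$\bullet$ Characterize extremal fields. This problem of \cite{CDD} is not addressed here.

\section{Proofs}

We drop the index $n$ and write $\eta_v=\ip{x_v}{G}$, where $G$ has the standard Gaussian law $\gamma$ on $\R^d$. Merging sites with the same $x_v$ changes none of the properties in question, so we identify $V$ with the set of vectors $x_v$. Put
\[
F(y)=\max_{x\in V}\ip xy,\qquad g=g(V)=\E F(G),
\]
and let $X(y)$ be a maximizer. The function $F$ is convex and $\sqrt n$-Lipschitz, $\nabla F=X$ almost everywhere, and $0\le g\le Ln$ with $L=\sqrt{2\log\lambda}$. Let $\mu$ be the law of $X(G)$. We write $G^t$ for a standard Gaussian vector with $\E[G^tG^{\mathsf T}]=tI$, jointly Gaussian with $G$.

Every $Q\in\mathcal Q_n(K)$ has the form $\ip{x_u}{Ax_v}$ with $0\preceq A\preceq I$ of rank at most $Kn$. Such an $A$ is dominated by the orthogonal projection onto its range. So in (ii) and (iii) we may replace the sets $\{Q(v,v)\ge\eps n\}$ by
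\[
V(E,\eps)=\{x\in V:|P_Ex|^2\ge\eps n\},\qquad\dim E\le Kn,
\]
where $P_E$ is the orthogonal projection onto the subspace $E$.

We use the following standard facts (see \cite{Led,LT}). If $f$ is $\kappa$-Lipschitz, then
\begin{equation}\label{eq:conc}
\E e^{\theta(f(G)-\E f(G))}\le e^{\theta^2\kappa^2/2},\qquad\P(f(G)\ge\E f(G)+z)\le e^{-z^2/(2\kappa^2)}.
\end{equation}
In particular, for $S\subseteq V$,
\begin{equation}\label{eq:muS}
\mu(S)\le2\exp\big(-(g-g(S))^2/(8n)\big).
\end{equation}
The relative entropy $D$ satisfies Gibbs' inequality $\int f\,d\nu\le D(\nu|\gamma)+\log\int e^fd\gamma$. Consequently, for $\kappa$-Lipschitz $f$ and Borel sets $\Omega$,
\begin{equation}\label{eq:ent}
\Big|\int f\,d\nu-\int f\,d\gamma\Big|\le\kappa\sqrt{2D(\nu|\gamma)},\qquad\nu(\Omega)\log\frac1{\gamma(\Omega)}\le D(\nu|\gamma)+\log2 .
\end{equation}
These bounds also hold for $\gamma_t=N(0,tI)$, $t\le1$. Finally, by Sudakov's minoration, a set $\mathcal K\subset\R^d$ with $\E\sup_{m\in\mathcal K}\ip mG=\omega$ contains an $\eps$-net of at most $\exp(C\omega^2/\eps^2)$ points.

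All the implications pass through one auxiliary condition. For $K\ge1$, let $\mathcal A_K$ consist of the constant maps $A(y)=u$ with $|u|^2\le n$ and the projections $A=P_E$ with $\dim E\le Kn$. For such maps
\begin{equation}\label{eq:cost}
D\big(\Law(G+\theta A(G))\,\big|\,\gamma\big)\le2\theta^2Kn\qquad\text{when }|\theta|\le\tfrac12 .
\end{equation}
Define
\[
\psi_K(\theta)=\limsup_{n\to\infty}\frac1n\sup_{A\in\mathcal A_K}\big[\E F(G+\theta A(G))-g\big].
\]
This function is convex, nonnegative and zero at the origin. The condition is
\begin{equation}\label{eq:C}
\psi_K(\theta)=o(\theta)\ \text{ as }\theta\downarrow0,\quad\text{for every }K\ge1.\tag{C}
\end{equation}
The theorems rest on two propositions, which are proved after them.

\begin{prop}\label{prop:chaos}
Condition \eqref{eq:C} implies {\rm(iv)}.
\end{prop}

\begin{prop}\label{prop:bad}
If \eqref{eq:C} fails, there are $\delta,\eps_0,c>0$ and, along a subsequence, sets $S_n\subseteq V$ with $\mu(S_n)\ge e^{-o(n)}$ and the following property. With probability at least $1-e^{-cn}$, every $W\subseteq S_n$ that satisfies {\rm(b)} and {\rm(c)} of Definition~\ref{def:mv} with parameters $\eps_0,\delta$ has at most $1/\eps_0$ elements.
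\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The last assertion is proved with Theorem~\ref{thm:hom}. By \eqref{eq:muS}, (ii) implies (iii).

\smallskip\noindent
\emph{{\rm(iii)} implies \eqref{eq:C}.} Let $A\in\mathcal A_K$ and $y=G+\theta A(G)$, and let $E$ be the span of the range of $A$. By convexity,
\[
\E F(y)-g\le\theta\,\E\ip{X(y)}{A(G)}\le\theta\sqrt{Kn}\,\big(\E|P_EX(y)|^2\big)^{1/2}.
\]
By (iii), \eqref{eq:ent} and \eqref{eq:cost}, we have $\P(X(y)\in V(E,\eps))\le2\theta^2K/c+o(1)$. Hence $\limsup_{\theta\downarrow0}\psi_K(\theta)/\theta\le\sqrt{K\eps}$ for every $\eps>0$.

\smallskip
Proposition~\ref{prop:chaos} leads from \eqref{eq:C} to (iv). Next put $\Lambda_n(\vartheta)=\log\E e^{\vartheta(F(G)-g)}$, which lies in $[0,\vartheta^2n/2]$, and $\Lambda=\limsup_n\Lambda_n/n$. Then (v) is equivalent to
\begin{equation}\label{eq:Lam}
\Lambda(\vartheta)=o(\vartheta^2)\quad\text{as }\vartheta\downarrow0 .
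\end{equation}
One direction is Chernoff's bound, with $\vartheta$ a large multiple of $z$. For the other, split the expectation according to the value of $F-g$ and use \eqref{eq:conc} where $F-g\ge4\vartheta n$. This gives
\[
e^{\Lambda_n(\vartheta)}\le e^{\eps\vartheta^2n}+e^{4\vartheta^2n}\,\P(F(G)\ge g+\eps\vartheta n)+1 .
\]

\noindent
\emph{{\rm(iv)} implies \eqref{eq:Lam}.} By the Gaussian covariance identity $\Cov(f_1(G),f_2(G))=\int_0^1\E\ip{\nabla f_1(G)}{\nabla f_2(G^t)}\,dt$,
\[
\Lambda_n'(\vartheta)=\vartheta\int_0^1\E\big[e^{\vartheta(F(G)-g)-\Lambda_n(\vartheta)}\ip{X(G)}{X(G^t)}\big]\,dt .
\]
The exponential weight has mean one and $L^2$ norm at most $e^{\vartheta^2n}$. If $p_n(t,\eps)$ is the probability in (iv), it follows that
\[
\Lambda_n(\vartheta)\le\frac{\vartheta^2n}2\int_0^1\min\big\{1,\ \eps+e^{\vartheta^2n}p_n(t,\eps)^{1/2}\big\}\,dt .
\]
Let $n\to\infty$ and then $\vartheta\downarrow0$. Fatou's lemma gives $\limsup\Lambda(\vartheta)/\vartheta^2\le\eps/2$.

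\smallskip\noindent
\emph{\eqref{eq:Lam} implies {\rm(ii)}.} Gibbs' inequality and \eqref{eq:cost} give $\vartheta\psi_K(\theta)\le2\theta^2K+\Lambda(\vartheta)$. Taking $\vartheta$ to be a large multiple of $\theta$ yields \eqref{eq:C}. Given $K\ge1$ and $\eps$, choose $\vartheta>0$ with $\Lambda(\vartheta)<\eps\vartheta^2/4$, and then $\theta\in(0,1)$ with $\psi_K(\theta)<\theta\eps\vartheta/8$. Let $S=V(E,\eps)$ be nonempty, and consider the convex function
\[
\varphi(a)=\E\max_{x\in S}\ip x{G+aP_EG}.
\]
The maximizer $x^0\in S$ of $\ip x{G-P_EG}$ is independent of $P_EG$. Integrating over $P_EG$ first and then using Jensen's inequality,
\[
\E e^{\vartheta F(G)}\ge\E e^{\vartheta\ip{x^0}G}\ge\exp\big(\vartheta\varphi(-1)+\vartheta^2\eps n/2\big).
\]
So for large $n$, uniformly in $E$, we have $\varphi(-1)\le g-\eps\vartheta n/4$ and $\varphi(\theta)\le g+\theta\eps\vartheta n/8$. Therefore
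\[
g(S)=\varphi(0)\le\frac{\varphi(\theta)+\theta\varphi(-1)}{1+\theta}\le g-\frac{\theta\eps\vartheta}{16}\,n .
\]

Thus (ii)--(v) and \eqref{eq:C} are all equivalent.

\smallskip\noindent
\emph{{\rm(ii)} implies {\rm(i)}.} Condition (ii) passes to the restriction of the field to any $S_n$ with $g(S_n)=g-o(n)$. It therefore suffices to deduce from (iv) that $V$ carries multiple valleys, which we do by the resampling construction of \cite{Cha09,CHL}. Fix $\delta>0$ and $\eps<\alpha$, and take $t\in(0,1)$ with $(1-t)L\le\delta/3$. For $i\le\lceil e^{cn}\rceil$ let $G_i=tG+\sqrt{1-t^2}\,Z_i$, with independent standard Gaussian vectors $Z_i$, and let $X_i=X(G_i)$. Then
\[
\ip{X_i}G=tF(G_i)+\ip{X_i}{G-tG_i},
\]
and $G-tG_i$ is independent of $G_i$. Hence $\P(\ip{X_i}G<g-\delta n)\le2e^{-\delta^2n/18}$. Any two of the $G_i$ have correlation $t^2$. If $c$ is small, (iv) and a union bound show that with probability tending to one all the $X_i$ satisfy (c), and $\ip{X_i}{X_j}<\eps n$ for all $i\ne j$. Since $\eps<\alpha$, these points are distinct.

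\smallskip\noindent
\emph{{\rm(i)} implies \eqref{eq:C}.} If \eqref{eq:C} fails, the sets of Proposition~\ref{prop:bad} satisfy $g(S_n)=g-o(n)$ by \eqref{eq:muS}. With $S_n=V$ off the subsequence, they do not carry multiple valleys.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hom}]
Here $\mu$ is uniform. The sum of the $\lfloor Kn\rfloor$ largest eigenvalues in \eqref{eq:eig} equals $\max_{\dim E\le Kn}\sum_{x\in S}|P_Ex|^2$. If (iii) holds with $(K,\eps,c)$ and $\mu(S)\ge e^{-cn/2}$, this is at most $(\eps+e^{-cn/2})n|S|$. Conversely, applying \eqref{eq:eig} to $S=V(E,2\eps)$ shows that this set has density less than $e^{-cn}$. So the eigenvalue condition is equivalent to (iii), and by Theorem~\ref{thm:main} it implies multiple valleys.

If the condition fails, so does \eqref{eq:C}. Take $S_n$ from Proposition~\ref{prop:bad}, and apply to it $N=\lceil(1+\log|V|)/\mu(S_n)\rceil=e^{o(n)}$ independent uniform symmetries of the covariance. With positive probability the images cover $V$. Each image has the property stated in Proposition~\ref{prop:bad}, because the symmetries preserve the law of the field. So along the subsequence, with probability at least $1-Ne^{-cn}$, every $W\subseteq V$ satisfying (b) and (c) has at most $N/\eps_0=e^{o(n)}$ elements.
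\end{proof}

The next proof uses the convexity of the set of disorders for which a given site is the maximizer, as does \cite{Eld}, in a Pr\'ekopa--Leindler argument in the manner of \cite{Mau}.

\begin{proof}[Proof of Proposition~\ref{prop:bad}]
There are $K\ge1$ and $\eps\in(0,1)$ with $\psi_K(\theta)>\eps\theta$ for all $\theta>0$. Put
\[
\theta_0=\frac\eps{8\sqrt K},\qquad\delta=\frac{\theta_0\eps}{16},\qquad\eps_1=\frac\eps{16\sqrt K},
\]
and fix $\theta\in(0,\theta_0]$. By convexity, for infinitely many $n$ there is $A\in\mathcal A_K$ such that $y^+=G+\theta A(G)$ and $X^+=X(y^+)$ satisfy $\E\ip{X^+}{A(G)}\ge\eps n$. Let $\nu$ be the law of $X^+$. Call a set $\{x:\ip xu\ge\eps_1n\}$ with $|u|^2\le n$ a \emph{cap}. We shall find $S$ with $\nu(S)\ge c$ such that, with probability at least $1-e^{-cn}$, the set $\{x\in S:\ip xG\ge g-\delta n\}$ lies in a single cap. Here $c>0$ does not depend on $\theta$.

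This suffices. By \eqref{eq:ent} and \eqref{eq:cost}, $\log(1/\mu(S))\le(2\theta^2Kn+\log2)/c$, and we let $\theta\to0$ along a diagonal sequence. Moreover, let $W$ lie in a cap and satisfy (b) with $\eps_0=\eps_1^2/2$. The squared norm of its barycenter is at least $2\eps_0n$ and at most $n/|W|+\eps_0n$, so $|W|\le1/\eps_0$.

If $A\equiv u$, take $S=\{x:\ip xu\ge\eps n/2\}$, for which $\nu(S)\ge\eps/2$. Now let $A=P$ be a projection, and put $y^-=G-\theta_0PG$. In the rest of the proof $x,x'$ range over the support of $\nu$. The function
\[
\chi\longmapsto\E\max_x\big(\ip x{y^-}-\chi(x)\big)+\sum_x\nu(x)\chi(x)
\]
is convex, differentiable and coercive modulo constants. At a minimum $\chi$, the maximizer $X^-$ of $\ip x{y^-}-\chi(x)$ has law $\nu$. Add a constant to $\chi$ so that the expected maximum is zero. Then $\chi\ge0$ and $\int\chi\,d\nu=\E\ip{X^-}{y^-}$.

For a function $\phi$ on the support of $\nu$ let
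\[
C_x(\phi)=\{y:\ip xy-\phi(x)>\ip{x'}y-\phi(x')\text{ for all }x'\ne x\}.
\]
The sets $C_x(\chi/2)$ are disjoint, and $\frac12(C_x(0)+C_x(\chi))\subseteq C_x(\chi/2)$. Since $\gamma$ is log-concave, for every vector $a$,
\begin{equation}\label{eq:PL}
\gamma(C_x(0)-a)\,\gamma(C_x(\chi)+a)\le\gamma(C_x(\chi/2))^2 .
\end{equation}
Let $\pi_x^\pm$ be the law of $y^\pm$ given $X^\pm=x$. These laws are carried by $C_x(0)$ and $C_x(\chi)$ respectively, and
\[
\sum_x\nu(x)D(\pi_x^\pm|\gamma)=D(\Law(y^\pm)|\gamma)+H(\nu),
\]
where $H$ is the Shannon entropy. For a probability measure $\pi$ carried by a set $C$, Gibbs' inequality gives
\[
\log\gamma(C-a)=\log\int_Ce^{\ip ay-|a|^2/2}d\gamma(y)\ge\int\ip ay\,d\pi-\frac{|a|^2}2-D(\pi|\gamma).
\]
Apply this to both factors in \eqref{eq:PL} with $a=\beta Px$, and average over $\nu$. Since $\sum_x\nu(x)\log\gamma(C_x(\chi/2))\le-H(\nu)$, the Shannon entropies cancel, and by \eqref{eq:cost}
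\[
\beta\big(\E\ip{PX^+}{y^+}-\E\ip{PX^-}{y^-}\big)\le\beta^2n+4\theta_0^2Kn .
\]
With $\beta=2\theta_0\sqrt K$, the difference in parentheses is at most $\eps n/2$. Its first term is at least $\eps n$, so $\E\ip{X^-}{PG}\ge\eps n/2$. Hence
\[
\int\chi\,d\nu=\E\ip{X^-}G-\theta_0\E\ip{X^-}{PG}\le g-8\delta n .
\]
Let $S=\{x:\chi(x)\le g-4\delta n\}$. Markov's inequality gives $\nu(S)\ge4\delta/L$, and the normalization of $\chi$ gives $\E\max_{x\in S}\ip x{y^-}\le g-4\delta n$. By \eqref{eq:conc}, outside an event of exponentially small probability,
\[
\max_{x\in S}\ip x{y^-}\le g-3\delta n\qquad\text{and}\qquad|PG|\le2\sqrt{Kn}.
\]
Then every $x\in S$ with $\ip xG\ge g-\delta n$ has $\ip x{PG}\ge2\delta n/\theta_0=\eps n/8$. So it lies in the cap with $u=PG/(2\sqrt K)$.
\end{proof}

We turn to Proposition~\ref{prop:chaos}. Let $B$ be a standard Brownian motion in $\R^d$. For $t\in(0,1)$ and $\theta>0$ set
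\[
U_t(y)=\E F(y+B_{1-t}),\qquad\Delta_{t,\theta}(y)=\max_{|u|^2\le n}U_t(y+\theta u)-U_t(y).
\]
The function $U_t$ is smooth, convex and $\sqrt n$-Lipschitz. The function $\Delta_{t,\theta}$ is $2\sqrt n$-Lipschitz with values in $[0,\theta n]$, and $\Delta_{t,\theta}/\theta$ is nondecreasing in $\theta$. So we may define
\[
r(t)=\lim_{\theta\downarrow0}\ \limsup_{n\to\infty}\ \frac{\E\Delta_{t,\theta}(B_t)}{\theta n}\in[0,1].
\]
The next lemma shows that $r(t)$ limits how well any near-maximizer can be predicted from the disorder at time $t$, even after a change of measure of entropy $o(n)$.

\begin{lemma}\label{lem:tilt}
Fix $t\in(0,1)$. Along a sequence of $n$, let $Y,Z$ be random vectors in $\R^d$, let $\tilde X$ be a random element of $V$, and let $\xi$ be any random variable. Suppose that
\[
D(\Law(Y)|\gamma_t),\qquad\E D(\Law(Z|Y,\xi)\,|\,\gamma_{1-t}),\qquad\E\big[F(Y+Z)-\ip{\tilde X}{Y+Z}\big]
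\]
are all $o(n)$. Then $\E\big|\E[\tilde X|Y,\xi]\big|^2\le(r(t)^2+o(1))n$.
\end{lemma}

\begin{proof}
Let $m=\E[\tilde X|Y,\xi]$ and $u=\sqrt n\,m/|m|$, with $u=0$ if $m=0$. Fix $\theta>0$ and take conditional expectations in
\[
F(Y+Z+\theta u)\ge\ip{\tilde X}{Y+Z}+\theta\ip{\tilde X}u .
\]
By the last two hypotheses and \eqref{eq:ent}, we get $U_t(Y+\theta u)\ge U_t(Y)+\theta\sqrt n|m|$ up to an error that is $o(n)$ in $L^1$. The first hypothesis, \eqref{eq:ent} and \eqref{eq:conc} give $\E|\Delta_{t,\theta}(Y)-\E\Delta_{t,\theta}(B_t)|=o(n)$. Thus $|m|/\sqrt n\le\E\Delta_{t,\theta}(B_t)/(\theta n)$ up to an error that is $o(1)$ in $L^1$. Since $|m|\le\sqrt n$, the claim follows on letting $\theta\downarrow0$.
\end{proof}

We now construct the selected maximizer. Fix $s\in(0,1)$. Choose a sequence of $n$, and $\theta=\theta_n\to0$ along it, such that $\E\Delta_{s,\theta}(B_s)/(\theta n)\to r(s)$. Let $h=h(B_s)$ be a measurably chosen maximizer of $U_s(B_s+h)$ over $|h|\le\theta\sqrt n$. For every $y$,
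\begin{equation}\label{eq:near}
F(y)-\ip{X(y+h)}y\le2\theta n .
\end{equation}
For $s\le t<1$ put
\[
m_t=\E[X(B_1+h)\,|\,B_s,B_t]=\nabla U_t(B_t+h).
\]
For $y\in\R^d$, the function $f_y(z)=F(y+\sqrt{1-s}\,z)/\sqrt{(1-s)n}$ is convex and $1$-Lipschitz, with gradient $X(y+\sqrt{1-s}\,z)/\sqrt n$. Let $w_i(y)$ be the squared $L^2(\gamma)$ norm of the Hermite component of degree $i$ of this gradient. Then $\sum_iw_i(y)\le1$ and
\begin{equation}\label{eq:series}
\frac1n\E|m_t|^2=\sum_{i\ge0}\E w_i(B_s+h)\Big(\frac{t-s}{1-s}\Big)^i .
\end{equation}
Passing to a subsequence, we assume that every coefficient converges. We denote the limit of \eqref{eq:series} by $q_s(t)$.

\begin{lemma}\label{lem:replica}
For $0<s<t<1$ we have $q_s(t)\le r(t)^2$ and $r(s)^4\le q_s(t)\,r(s^2/t)^2$.
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:tilt} with $Y=B_t$, $Z=B_1-B_t$, $\xi=B_s$ and $\tilde X=X(B_1+h)$, in view of \eqref{eq:near}. By convexity $\ip{m_s}h\ge\Delta_{s,\theta}(B_s)$, so
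\begin{equation}\label{eq:ms}
\E|m_s|^2\ge(r(s)^2-o(1))n .
\end{equation}

We next show that $m_t$ has little entropy given $B_t$. The argument is the one by which level sets near the maximum are shown to be small in \cite[Theorem 1.1]{CDD}. Let
\[
\mathcal K(y)=\{\nabla U_t(y+h'):|h'|\le\theta\sqrt n\},\qquad\omega(y)=\E\sup_{m\in\mathcal K(y)}\ip mG .
\]
Then $m_t\in\mathcal K(B_t)$. Also $0\le\omega\le Ln$, because $\mathcal K(y)$ lies in the convex hull of $V$. For $m\in\mathcal K(y)$ and every $z$, convexity gives
\[
U_t(y+z)\ge U_t(y)+\ip mz-2\theta n .
\]
Take $y=B_t$ and $z=\sqrt\theta\,G$ with $G$ independent of $B$, maximize over $m$, and average. This yields
\[
\sqrt\theta\,\E\omega(B_t)\le(\sqrt{1+\theta}-1)g+2\theta n,
\]
so $\E\omega(B_t)=O(\sqrt\theta\,n)$. By Sudakov's minoration, $\mathcal K(B_t)$ has a $\theta^{1/8}\sqrt n$-net whose expected log-cardinality is $O(\theta^{1/4}n)$. Let $\hat m$ be a point of this net nearest to $m_t$. Then
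\[
|\hat m-m_t|\le\theta^{1/8}\sqrt n,\qquad H(\hat m\,|\,B_t)=o(n).
\]

Let $B'$ be a Brownian motion independent of $B$, and put
\[
Y=\tfrac stB_t,\qquad Z=B_s+B'_{1-s}-Y,\qquad\xi=\hat m,\qquad\tilde X=X(Y+Z+h).
\]
Then $Y$ has law $\gamma_{s^2/t}$, and $Z$ is independent of $Y$ with law $\gamma_{1-s^2/t}$. The second quantity in Lemma~\ref{lem:tilt} is the conditional mutual information $I(Z;\hat m\,|\,B_t)$, which is at most $H(\hat m\,|\,B_t)=o(n)$. The third is $o(n)$ by \eqref{eq:near}. Since $\E[\tilde X|B]=m_s$, the lemma shows that $\bar m=\E[m_s|B_t,\hat m]$ satisfies $\E|\bar m|^2\le(r(s^2/t)^2+o(1))n$. Finally,
\[
\E|m_s|^2=\E\ip{m_t}{m_s}=\E\ip{\hat m}{\bar m}+o(n)\le\big(q_s(t)^{1/2}\,r(s^2/t)+o(1)\big)n .
\]
Together with \eqref{eq:ms} this gives the second bound.
\end{proof}

Lemma~\ref{lem:replica} makes $\log r$ convex in $\log t$, in analogy with the log-convexity in the noise parameter used in \cite{Cha09,Eld}. The fact that \eqref{eq:series} involves only integer powers gives more.

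\begin{lemma}\label{lem:uniform}
If $r$ is not identically zero, there is $c_0>0$ such that $q_s(1/2)\ge c_0$ for all $s\in(0,1/2)$.
\end{lemma}

\begin{proof}
Let $\Gamma(T)=-2\log r(e^{-T})\in[0,\infty]$. By Lemma~\ref{lem:replica},
\[
2\Gamma(T)\ge\Gamma(T-b)+\Gamma(T+b)\qquad\text{for }0<b<T .
\]
If $\Gamma(T_0)$ is finite, then $\Gamma$ is finite on $(0,2T_0)$, and hence everywhere. Being nonnegative and midpoint concave on $(0,\infty)$, it is concave and nondecreasing. Let $A=\lim_{T\to\infty}\Gamma(T)/T$ and $j=\lfloor A\rfloor$. The function $\ell(T)=\Gamma(T)-jT$ is concave and nondecreasing, and $\ell(T)/T\to A-j<1$. For $s=e^{-T}$ and $t=se^b$ with $0<b<T$, Lemma~\ref{lem:replica} reads
\begin{equation}\label{eq:sandwich}
t^je^{\ell(T+b)-2\ell(T)}\le q_s(t)\le t^je^{-\ell(T-b)} .
\end{equation}
The left side is at least $t^je^{-\ell(T)}$. So it suffices to prove that $\ell$ is bounded above.

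Let $0<a<b<T$, $t_1=se^a$ and $t_2=se^b$. The series for $q_s$ has nonnegative coefficients of sum at most one. Separating the terms of degree at most $j$ from the others,
\[
q_s(t_2)\le\Big(\frac{t_2-s}{t_1-s}\Big)^jq_s(t_1)+t_2^{j+1}\le\frac{(t_2/t_1)^j}{(1-e^{-a})^j}\,q_s(t_1)+t_2^{j+1}.
\]
With \eqref{eq:sandwich} this gives
\[
e^{\ell(T+b)-\ell(T)}\le(1-e^{-a})^{-j}e^{\ell(T)-\ell(T-a)}+e^{\ell(T)-(T-b)} .
\]
Fix $\beta_2\in(0,1-(A-j))$. Then fix $\beta_1\in(0,\beta_2)$ so small that $\kappa=(1+\beta_2)/(1-\beta_1)$ satisfies $\kappa\beta_1/\beta_2\le1/2$. Take $a=\beta_1T$ and $b=\beta_2T$. The last term above is then exponentially small in $T$, and the term before it is at least one. Taking logarithms and using concavity, with $\ell'$ the right derivative,
\[
\beta_2T\,\ell'((1+\beta_2)T)\le\beta_1T\,\ell'((1-\beta_1)T)+O(e^{-cT})
\]
for some $c>0$. Hence $d_k=\kappa^k\ell'(\kappa^k)$ satisfies $d_{k+1}\le d_k/2+O(e^{-c\kappa^k})$, and $\sum_kd_k<\infty$. Since $\ell(\kappa^{k+1})-\ell(\kappa^k)\le(\kappa-1)d_k$, the function $\ell$ is bounded above.
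\end{proof}

The remaining ingredient plays for convex functions the role that the Benjamini--Kalai--Schramm theorem \cite{BKS} plays for monotone Boolean functions. See \cite{DNS} for other instances of this analogy. We prove it at the end of the section.

\begin{lemma}\label{lem:hermite}
For every $\eps>0$ there is $c>0$, independent of $d$, with the following property. Let $f:\R^d\to\R$ be convex and $1$-Lipschitz, and let $w_i$ be the squared $L^2(\gamma)$ norm of the Hermite component of degree $i$ of $\nabla f$. If $\sum_i2^{-i}w_i\ge\eps$, then $w_0+w_1\ge c$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:chaos}]
Suppose that (iv) fails for some $t$ and $\eps$. Then, along a subsequence and for one choice of sign, the event $\{\pm\ip{X(G)}{X(G^t)}\ge\eps n\}$ has probability $e^{-o(n)}$. Write $G=Y+Z$ with $Y=tG^t$, and condition on this event. The law of $(Y,Z)$ then has entropy $o(n)$ relative to $\gamma_{t^2}\otimes\gamma_{1-t^2}$. By the chain rule, Lemma~\ref{lem:tilt} applies with $\tilde X=X(G)$ and trivial $\xi$. Since $X(G^t)$ is a function of $Y$, it gives $r(t^2)\ge\eps$.

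Let $c_0$ be given by Lemma~\ref{lem:uniform}, and let $c_1\in(0,1]$ be the constant of Lemma~\ref{lem:hermite} for $\eps=c_0/4$. Put $K=1+4L^2/c_1$ and $C_0=24L/c_0+2L$. Assume \eqref{eq:C}. Choose $\theta_1>0$, $M>0$, $\theta_2>0$ and $s\in(0,1/2)$, in this order, so that
\begin{gather*}
\psi_K(\theta_1)\le\frac{\theta_1c_1}{20},\qquad\frac{\sqrt{2\log(60/c_1)}}M\le\frac{\theta_1c_1}{20},\qquad\psi_K(\theta_2)\le\frac{\theta_2c_1}{20M},\\
2C_0\sqrt s\le\min\Big\{\frac{\theta_1c_1}{20},\frac{\theta_2c_1}{20M}\Big\}.
\end{gather*}
Consider large $n$ in the sequence that defines $q_s$, and let $y=B_s+h$. By \eqref{eq:series} and Lemma~\ref{lem:uniform}, $\sum_i2^{-i}w_i(y)\ge c_0/4$ with probability at least $c_0/4$. Since $\E\max_{x\in V}|\ip xG|\le2Ln$, we also have $\E\max_{x\in V}|\ip xy|\le3L\sqrt s\,n$. By Markov's inequality and Lemma~\ref{lem:hermite}, there is a deterministic $y$ with
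\[
w_0(y)+w_1(y)\ge c_1,\qquad\max_{x\in V}|\ip xy|\le24L\sqrt s\,n/c_0 .
\]
Fix this $y$ and let $X_y=X(y+\sqrt{1-s}\,G)$. For any integrable vector field $v$, the quantities $\E F(G+v(G))$ and $\E F(y+\sqrt{1-s}\,G+v(G))$ differ by at most $C_0\sqrt s\,n$. Using this for $v$ and for $0$, and the convexity of $F$,
\begin{equation}\label{eq:response}
\E F(G+v(G))\ge g+\E\ip{X_y}{v(G)}-2C_0\sqrt s\,n .
\end{equation}

Let $b=\E X_y$ and $J=\E[X_yG^{\mathsf T}]$. By Gaussian integration by parts, $J$ is $\sqrt n$ times the mean of the distributional Hessian of $f_y$, so it is symmetric and positive semidefinite. With $\|\cdot\|$ the Frobenius norm,
\[
\tr J=\E\ip{X_y}G\le Ln,\qquad c_1n\le|b|^2+\|J\|^2=n\big(w_0(y)+w_1(y)\big)\le n .
\]
The eigenvalues below $c_1/(4L)$ contribute at most $c_1n/4$ to $\|J\|^2$. So one of two cases occurs.

In the first case, the eigenvalues in $[c_1/(4L),M]$ contribute at least $c_1n/4$. Their eigenvectors span a space $E$ with $\dim E\le Kn$ and $\tr(P_EJ)\ge c_1n/(4M)$. By \eqref{eq:response} with $v=\theta_2P_EG$,
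\[
\E F(G+\theta_2P_EG)\ge g+\frac{4\theta_2c_1}{20M}\,n .
\]
For large $n$ this contradicts the choice of $\theta_2$.

In the second case, $|b|^2$ and the squares of the eigenvalues above $M$ sum to at least $c_1n/4$. Let $E$ be spanned by $b$ and the corresponding eigenvectors. Then $\dim E\le1+n/M^2$, and Bessel's inequality gives
\[
\E|P_EX_y|^2\ge|b|^2+\|P_EJ\|^2\ge c_1n/4 .
\]
For $v=\theta_1P_EX_y$, the right side of \eqref{eq:response} is therefore at least $g+4\theta_1c_1n/20$. The ball of radius $\sqrt n$ in $E$ has a $(c_1\sqrt n/20)$-net $\mathcal N$ with at most $(60/c_1)^{\dim E}$ points. By \eqref{eq:conc}, the left side of \eqref{eq:response} is at most
\begin{align*}
\E\max_{u\in\mathcal N}F(G+\theta_1u)+\frac{\theta_1c_1n}{20}
&\le\max_{u\in\mathcal N}\E F(G+\theta_1u)+\sqrt{2n\log|\mathcal N|}+\frac{\theta_1c_1n}{20}\\
&\le g+\Big(\frac{3\theta_1c_1}{20}+o(1)\Big)n .
\end{align*}
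This is again a contradiction.
\end{proof}

It remains to prove Lemma~\ref{lem:hermite}, for which we need a statement about tensors. Let $\Xi\in(\R^d)^{\otimes p}$, and let $S$ be a nonempty proper subset of the slots $\{1,\dots,p\}$. Let $\Xi_S$ be $\Xi$ viewed as a matrix, with rows indexed by the slots in $S$ and columns by the other slots. Put
\[
\rho_S=\Xi_S\Xi_S^{\mathsf T},\qquad N_S=\|\rho_S\|,\qquad\Xi^S=\rho_S^{1/2}\,\Xi ,
\]
where $\rho_S^{1/2}$ acts on the slots in $S$. The singular value decomposition of $\Xi_S$ shows that $\Xi^S=\Xi^{S^c}$ and $\|\Xi^S\|=N_S=N_{S^c}$. The partial trace of $\rho_S$ over $I\subsetneq S$ is $\rho_{S\setminus I}$. Below, $C_p$ denotes constants that depend only on $p$.

\begin{lemma}\label{lem:tensor}
Let $p\ge3$, and let $T\in(\R^d)^{\otimes p}$ be symmetric with $\|T\|=1$. There are a tensor $\Xi$, a set $S$ with $|S|<p/2$, and slots $i\in S$, $j\notin S$, such that $\ip T{\Xi^S}\ge1/C_p$, and $N_R\le C_p$ for every set $R$ that contains exactly one of $i,j$.
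\end{lemma}

\begin{proof}
If $S$ and $S'$ are disjoint, then $\ip{\Xi^S}{\Xi^{S'}}\ge0$, since the two positive operators commute. The same holds for nested sets, on passing to a complement.

Now suppose that $A=S\setminus S'$, $B=S'\setminus S$ and $I=S\cap S'$ are nonempty. For a second tensor $\tilde\Xi$ we claim that
\begin{equation}\label{eq:cross}
|\ip{\Xi^S}{\tilde\Xi^{S'}}|\le(N_A\tilde N_AN_B\tilde N_B)^{1/2}.
\end{equation}
This is a form of the operator weak monotonicity of Lin, Kim and Hsieh \cite{LKH}, and it has a short direct proof. In a basis of the slots $I$, write $\rho_S^{1/2}=(M_{kl})$, $\tilde\rho_{S'}^{1/2}=(\tilde M_{km})$, $\Xi=(\Xi_l)$ and $\tilde\Xi=(\tilde\Xi_m)$. The blocks $M_{kl}$ act on the slots $A$ and the blocks $\tilde M_{km}$ on the slots $B$, so they commute. Therefore
\[
\ip{\Xi^S}{\tilde\Xi^{S'}}=\sum_{k,l,m}\ip{M_{kl}\Xi_l}{\tilde M_{km}\tilde\Xi_m}=\sum_{k,l,m}\ip{\tilde M_{km}^{\mathsf T}\Xi_l}{M_{kl}^{\mathsf T}\tilde\Xi_m}.
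\]
Since $\sum_{k,l}M_{kl}M_{kl}^{\mathsf T}=\rho_A$ and $\sum_{k,m}\tilde M_{km}\tilde M_{km}^{\mathsf T}=\tilde\rho_B$, Cauchy--Schwarz bounds this by $\tr(\rho_B\tilde\rho_B)^{1/2}\tr(\rho_A\tilde\rho_A)^{1/2}$. This proves \eqref{eq:cross}.

Call a nonempty set $S$ \emph{small} if $|S|<p/2$. Let $\mathcal F$ consist of all small sets and, when $p$ is even, of one set from each complementary pair of sets of size $p/2$, except that one such pair $\{S_0,S_0^c\}$ is left out. Put $c_S=2^{-(p+1)|S|}$. The function
\[
\Xi\longmapsto\frac13\sum_{S\in\mathcal F}c_S\tr\rho_S^{3/2}-\ip T\Xi
\]
is differentiable and tends to infinity with $\|\Xi\|$. At a minimum,
\begin{equation}\label{eq:decomp}
T=\sum_{S\in\mathcal F}c_S\,\Xi^S .
\end{equation}
Let $u^2=\sum_{S\text{ small}}c_S^2N_S^2$. If $S,S'\in\mathcal F$ are neither disjoint nor nested, then $S\setminus S'$ and $S'\setminus S$ are small, and \eqref{eq:cross} gives $c_Sc_{S'}|\ip{\Xi^S}{\Xi^{S'}}|\le4^{-p-1}u^2$. There are at most $4^p$ such ordered pairs. So \eqref{eq:decomp} yields
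\begin{equation}\label{eq:coercive}
1\ge\sum_{S\in\mathcal F}c_S^2N_S^2-\frac{u^2}4,\qquad\sum_{S\text{ small}}c_S\ip T{\Xi^S}\ge\frac{3u^2}4 .
\end{equation}
The first bound shows that $N_R\le C_p$ for all $R\ne S_0,S_0^c$, and that $u\le2$.

We claim that $|\ip T{\Xi^S}|\le C_pu$ for every $S\in\mathcal F$. For small $S$ this holds because $\|\Xi^S\|=N_S$. If $|S|=p/2$, let $\tilde\Xi$ be the image of $\Xi$ under a permutation of the slots that takes $S$ to $S_0$. By the symmetry of $T$,
\[
\ip T{\Xi^S}=\ip T{\tilde\Xi^{S_0}}=\sum_{S'\in\mathcal F}c_{S'}\ip{\Xi^{S'}}{\tilde\Xi^{S_0}} .
\]
A term with $S'$ small is at most $uN_S\le C_pu$ in absolute value. If $|S'|=p/2$, then $S'\ne S_0,S_0^c$, so $S'\setminus S_0$ and $S_0\setminus S'$ are small. By \eqref{eq:cross} such a term is at most $C_pu^2$ in absolute value. This proves the claim.

Pairing \eqref{eq:decomp} with $T$ now gives $u\ge1/C_p$. By the second bound in \eqref{eq:coercive}, some small $S$ has $\ip T{\Xi^S}\ge1/C_p$. If $p$ is odd, take any $i\in S$ and $j\notin S$. If $p$ is even, $S$ splits one of the sets $S_0,S_0^c$, and we take $i\in S$ and $j\notin S$ within that set. Then neither $S_0$ nor $S_0^c$ contains exactly one of $i,j$.
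\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:hermite}]
By mollifying, we may assume that $f$ is smooth with bounded derivatives. Let $T_p=\E\nabla^pf(G)$. Then $w_{p-1}=\|T_p\|^2/(p-1)!$ and $\sum_iw_i\le1$. We prove that for $p\ge3$,
\begin{equation}\label{eq:induct}
\|T_p\|\le C_p\sqrt\delta,\qquad\text{where }\delta=\max_{2\le l<p}\|T_l\| .
\end{equation}
By induction, each $w_i$ with $i\ge2$ then tends to zero with $w_1$, uniformly in $f$ and $d$. This implies the lemma.

For $A\in(\R^d)^{\otimes k}$ let $I_k(A)=\sum A_{i_1\dots i_k}:\!G_{i_1}\cdots G_{i_k}\!:$ be the associated Wick polynomial. We recall from \cite{Jan} that $\|I_k(A)\|_{L^2}\le\sqrt{k!}\,\|A\|$ and $\E[\phi(G)I_k(A)]=\ip{\E\nabla^k\phi(G)}A$. Also, $I_k(A)I_l(A')$ is the sum, over all partial matchings of the slots of $A$ with those of $A'$, of the Wick polynomials of the contracted tensors. For a matrix-valued polynomial $Y$ of degree at most $k$, expansion in Hermite components gives
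\begin{equation}\label{eq:pair}
|\E\ip{\nabla^2f(G)}Y|\le C_k\|Y\|_{L^2}\max_{2\le l\le k+2}\|T_l\| .
\end{equation}

Assume $T_p\ne0$ and apply Lemma~\ref{lem:tensor} to $T_p/\|T_p\|$. Write the singular value decomposition of $\Xi_S$ as $\sum_ms_m\,e_m\otimes e_m'$, so that $\Xi^S=\sum_ms_m^2\,e_m\otimes e_m'$. Let $Z_m$ be the $\R^d$-valued Wick polynomial of $s_me_m$ in which slot $i$ is left free. Let $Z_m'$ be that of $s_me_m'$ in which slot $j$ is left free. Put
\[
Y=\sum_mZ_mZ_m^{\mathsf T},\qquad Y'=\sum_mZ_m'Z_m'^{\mathsf T},\qquad Y''=\sum_mZ_mZ_m'^{\mathsf T}.
\]
By the product formula, $Y$ is a sum of at most $C_p$ Wick polynomials. The coefficient tensor of each arises by matching two sets $R_1,R_2\subseteq S\setminus\{i\}$. It has the form $M_1M_2^{\mathsf T}$ with $M_1M_1^{\mathsf T}=\rho_{S\setminus R_1}$ and $M_2M_2^{\mathsf T}=\rho_{S\setminus R_2}$. Its norm is therefore at most $(N_{S\setminus R_1}N_{S\setminus R_2})^{1/2}$. This is at most $C_p$, because both sets contain $i$ and not $j$. Hence $\|Y\|_{L^2}\le C_p$, and in the same way $\|Y'\|_{L^2}\le C_p$. Since $\|Y''\|^2\le\|Y\|\,\|Y'\|$ pointwise, also $\|Y''\|_{L^2}\le C_p$.

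The Hermite component of $Y''$ of top degree $p-2$ is the Wick polynomial of $\Xi^S$ with slots $i,j$ left free. Applying \eqref{eq:pair} to the other components,
\[
\E\ip{\nabla^2f(G)}{Y''}\ge\ip{T_p}{\Xi^S}-C_p\delta\ge\|T_p\|/C_p-C_p\delta .
\]
On the other hand, $\nabla^2f$ is positive semidefinite, so by Cauchy--Schwarz
\[
\big(\E\ip{\nabla^2f(G)}{Y''}\big)^2\le\E\ip{\nabla^2f(G)}Y\cdot\E\ip{\nabla^2f(G)}{Y'} .
\]
The degree of $Y$ is at most $2(|S|-1)\le p-3$. By \eqref{eq:pair}, the first factor on the right is thus at most $C_p\delta$, and the second is at most $C_p$. As $\delta\le C_p$, this proves \eqref{eq:induct}.
\end{proof}

\end{document}
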